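\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hilb}{\operatorname{-Hilb}}
\newcommand{\bb}{\mathbf}

\title{An integral McKay correspondence for every finite subgroup of $\SL(3,\C)$}
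\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G\subset\SL(3,\C)$ be any finite subgroup. We give a formula in the Chern classes of the tautological bundles that attaches to the irreducible representations of $G$ a canonical basis of the integral cohomology of $G\Hilb(\C^3)$. We then extend Craw's graded basis from Abelian groups to all $G$. On a suitable iterated Hilbert scheme, each compact exceptional surface is marked with an irreducible representation, and the first Chern classes of the bundles of the unmarked nontrivial representations form a $\Z$-basis of $H^2$. This yields a graded integral basis, indexed by the irreducible representations, on every projective crepant resolution of $\C^3/G$.
\end{abstract}

\section{Introduction}

Let $G\subset\SL(3,\C)$ be finite. By Bridgeland, King and Reid~\cite{BKR}, the scheme $Y=G\Hilb(\C^3)$ is a crepant resolution of $\C^3/G$, and its tautological bundles $\R_\rho$, for $\rho\in\Irr G$, form a basis of $K(Y)$. Guided by the surface case~\cite{GSV}, Reid~\cite{Reid} conjectured that their Chern classes can be combined to give a bijection
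\begin{equation}\label{bij}
\Irr G\ \longleftrightarrow\ \text{a basis of }H^*(Y,\Z).
\end{equation}
Craw~\cite{Craw} proved this for Abelian $G$ and left the non-Abelian case open. In his construction each compact exceptional surface is marked with a character and gives a relation in $\Pic(Y)$. The relations produce a basis of $H^4$, and the unmarked nontrivial characters give a basis of $H^2$.

The marking, known as Reid's recipe, has since been lifted to the derived category~\cite{CL,CCL} and extended to dimer models~\cite{CHT}. Nolla de Celis~\cite{Nolla} worked out examples with $G$ non-Abelian. For arbitrary $G$, Craw~\cite{Gale} showed that the relations between the bundles $\det\R_\rho$ are given by the multiplicities of the transforms of the simple modules along the compact surfaces. Craw, Lin and Yamagishi~\cite{CLY} proved that these transforms are shifts of sheaves for nontrivial $\rho$, so that the matrix of multiplicities is sign-coherent. These results do not select a basis from among the $c_1(\R_\rho)$, because a generating set of a lattice need not contain a basis. What is needed is a maximal minor of the matrix equal to $\pm1$.

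We establish (\ref{bij}) for all $G$, in two forms. For $E\in K(Y)$, define $\lambda(E)\in H^4(Y,\Z)$ by its values on the compact exceptional surfaces $S$:
\begin{equation}\label{lambda}
\lambda(E)\cdot S=\tfrac12\,c_1(E)\cdot(c_1(E)-S)\cdot S-c_2(E)\cdot S .
\end{equation}

\begin{theorem}\label{thmA}
Let $G\subset\SL(3,\C)$ be any finite subgroup and let $Y=G\Hilb(\C^3)$. The class $1$ and the classes $c_1(\R_\rho)+\lambda(\R_\rho)$, for $\rho$ nontrivial and irreducible, form a $\Z$-basis of $H^*(Y,\Z)$. The same holds on every moduli space $\mathcal M_\theta$ of $G$-constellations with $\theta$ generic.
\end{theorem}

This basis involves no choices and the proof is short. It is not graded, and Remark~\ref{natural} shows that a graded basis cannot in general be natural. Our main result is the graded statement. For $N$ normal in $G$, let
\[
Y_N=(G/N)\Hilb\big(N\Hilb(\C^3)\big)
\]
be the iterated Hilbert scheme of Ishii, Ito and Nolla de Celis~\cite{IIN}. It is one of the spaces $\mathcal M_\theta$, and $Y_G=G\Hilb(\C^3)$.

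\begin{theorem}\label{thmB}
Every finite subgroup $G\subset\SL(3,\C)$ has a normal subgroup $N$ for which the compact exceptional surfaces $S\subset Y_N$ can be marked with distinct nontrivial irreducible representations $\rho_S$ so that:
\begin{enumerate}
\item[(i)] the classes $c_1(\R_\rho)$ of the unmarked nontrivial $\rho\in\Irr G$ form a $\Z$-basis of $H^2(Y_N,\Z)$;
\item[(ii)] the virtual bundle $\V_S$ of (\ref{VS}) involves $\R_{\rho_S}$, has rank zero and trivial determinant, and the classes $c_2(\V_S)$ form the $\Z$-basis of $H^4(Y_N,\Z)$ dual to the surfaces.
\end{enumerate}
Consequently (\ref{bij}) holds, with a graded basis, on every projective crepant resolution of $\C^3/G$.

One may take $N=G$ if $G$ is Abelian, or irreducible and not solvable, or $\Delta(3r^2)$ or $\Delta(6r^2)$, or the determinant one subgroup of a group generated by reflections of order two.
\end{theorem}

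For Abelian $G$ we recover Craw's basis. For the groups outside the last list, $N$ is an explicit Abelian subgroup. We do not know whether $N=G$ works for them too. For these groups, the degree two part of our graded basis on $G\Hilb(\C^3)$ consists of strict transforms of tautological determinants from $Y_N$.

In \S\ref{s2} we prove Theorem~\ref{thmA} and reduce Theorem~\ref{thmB} to finding a unimodular minor. In \S\ref{s3} we show how to compute the matrix. We then follow the classification of the groups. Craw's theorem is the starting point for monomial groups (\S\ref{s4}). For the polyhedral and Hessian groups (\S\S\ref{s5}--\ref{s6}) the problem reduces to finitely many small matrices. In \S\ref{s7} we work on $G\Hilb(\C^3)$ itself, where linkage of clusters pairs off the irreducible representations.

\section{Tautological bundles and integral cohomology}\label{s2}

Write $P=\C[x,y,z]$, and let $V\subset P$ be the representation on linear forms. We use the same symbol for a semi-invariant function and its character. We need the following facts.

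\begin{itemize}
\item For generic $\theta$, the space $Y=\mathcal M_\theta$ is a projective crepant resolution. Its universal family is a sheaf of $P$-modules $\R=\bigoplus\R_\rho\otimes\rho$, with $\R_1=\OO_Y$. The functor $\mathbf R\Gamma(-\otimes\R)$ is a derived equivalence taking $\R_\sigma^\vee$ to $P\otimes\sigma$, so the $\R_\rho$ form a basis of $K(Y)$~\cite{BKR,CI}. Every projective crepant resolution is some $\mathcal M_\theta$~\cite{Yam}.
\item Suppose that $g\in G$ acts on eigencoordinates by $e^{2\pi i\alpha_j}$, with $0\le\alpha_j<1$. It is \emph{junior} if $\sum\alpha_j=1$. Exceptional prime divisors correspond to junior conjugacy classes. The valuation of the divisor is the restriction of the monomial valuation $v_g$ with weights $\alpha_j$, and the divisor is compact exactly when all $\alpha_j>0$~\cite{IR}.
\item $H^*(Y,\mathbb Q)$ lies in even degrees and has dimension $|\Irr G|$~\cite{IR,Bat}.
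\end{itemize}

\begin{lemma}\label{top}
The group $H^*(Y,\Z)=H^0\oplus H^2\oplus H^4$ is free and is generated by classes of subvarieties. Moreover, $H^4$ is dual to the free Abelian group on the compact exceptional surfaces.
\end{lemma}
\begin{proof}
The scaling action of $\C^*$ lifts to $Y$, and every point has a limit as $t\to0$. So $Y$ is filtered by affine bundles over the fixed components, which are smooth and projective~\cite{BB}. This stratification is rationally perfect, so the vanishing of odd cohomology forces each fixed curve to be rational. A fixed surface has an open attracting set. It is therefore unirational, hence rational.

Thus the Borel--Moore homology of each stratum is free, even and algebraic. The long exact sequences give the same for $Y$, and we apply Poincar\'e duality. Finally, $Y$ is homotopy equivalent to the fibre $F$ over the origin, whose two-dimensional components are the compact surfaces.
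\end{proof}

By Riemann--Roch, the right side of (\ref{lambda}) equals $\chi(E\otimes\OO_S)-\rk(E)\chi(\OO_S)$. Hence $\lambda$ is integral and additive.

\begin{proposition}\label{kappa}
The map $\kappa=\rk+c_1+\lambda\colon K(Y)\to H^*(Y,\Z)$ is an isomorphism of groups. In particular, $\Pic(Y)\cong H^2(Y,\Z)$.
\end{proposition}
\begin{proof}
We have $\kappa(\OO_Y)=1$, $\kappa(\OO_D)\equiv[D]$ modulo $H^4$ for a divisor $D$, and $\kappa(\OO_C)=[C]$ for a curve $C$. By Lemma~\ref{top}, $\kappa$ is a surjection between free groups of equal rank. A line bundle with $c_1=0$ has $\kappa=1$. Its class in $K(Y)$ is therefore that of $\OO_Y$, and taking determinants shows that it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Apply $\kappa$ to the basis of $K(Y)$ consisting of $\OO_Y$ and the classes $\R_\rho-(\dim\rho)\OO_Y$ for $\rho\ne1$.
\end{proof}

Let $\K=\Lambda^\bullet V\otimes\R$ be the Koszul complex computing $\R\otimes^{\mathbf L}_P\C$, and put $\K_\rho=\Hom_G(\rho,\K)$. These complexes are exact away from $F$. For a compact surface $S$, take lengths at its generic point and define
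\begin{equation}\label{VS}
n(\rho,S)=\sum_i(-1)^i\operatorname{length}_S H_i(\K_\rho),\qquad
\V_S=-\sum_{\rho\in\Irr G}n(\rho,S)\,\R_\rho .
\end{equation}
The next statement is Craw's Gale duality~\cite{Gale}, in the form that we need.

\begin{proposition}\label{dual}
$\V_S$ has rank zero and trivial determinant, and $c_2(\V_S)\cdot S'=\delta_{SS'}$.
\end{proposition}
\begin{proof}
By Proposition~\ref{kappa} there is a unique $E$ with $\rk E=0$, $c_1(E)=0$ and $c_2(E)\cdot S'=\delta_{SS'}$. The Koszul complex of $P\otimes\sigma$ resolves $\sigma$, so $\chi(\R_\sigma^\vee\otimes\K_\rho)=\delta_{\sigma\rho}$. Hence the coefficient of $\R_\rho$ in $E$ is $\chi(E^\vee\otimes\K_\rho)$. By Riemann--Roch, $\chi(E^\vee\otimes-)$ vanishes on sheaves with compact support of dimension at most one, and takes the value $-\delta_{SS'}$ on $\OO_{S'}$. So $E=\V_S$.
\end{proof}

We regard $n$ as a matrix with a row for each surface and a column for each irreducible representation.

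\begin{definition}
A \emph{marking set} is a subset $M\subset\Irr G\smallsetminus\{1\}$ whose columns form a square matrix of determinant $\pm1$.
\end{definition}

\begin{lemma}\label{crit}
$M$ is a marking set if and only if the classes $c_1(\R_\rho)$ with $\rho\notin M\cup\{1\}$ form a basis of $H^2(Y,\Z)$.
\end{lemma}
\begin{proof}
The kernel of the surjection $c_1\colon K(Y)\to H^2$ has a basis consisting of $\OO_Y$ and the $\V_S$. So both conditions say that the $\V_S$ and the $\R_\rho$ with $\rho\notin M$ together form a basis of $K(Y)$.
\end{proof}

\section{How to calculate the relations}\label{s3}

Put $X=N\Hilb(\C^3)$, $H=G/N$ and $Y=Y_N$. Write $\R_X$ and $\K_X$ for the universal family and the Koszul complex on $X$. By~\cite[\S2]{IIN}, one obtains $\R$ by pulling $\R_X$ back to the universal $H$-cluster and pushing down to $Y$. The same operation takes $\K_X$ to $\K$.

The generic fibre of $\R$ is the field $\C(x,y,z)$. Let $S$ correspond to $g$. A basis of $\R_\rho$ at the generic point of $S$, evaluated on a basis of $\rho$, gives a square matrix over this field. Let $d_S(\rho)$ be the value of $v_g$ on its determinant. The function $d_S$ is additive in $\rho$.

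\begin{lemma}\label{dform}
$n(\rho,S)=d_S(\rho\otimes V^*)-d_S(\rho\otimes V)$.
\end{lemma}
\begin{proof}
The alternating sum of lengths is the valuation of the determinant of the generically exact complex $\K_\rho$. Its terms in degrees $0,\dots,3$ are $\R_\rho$, $\R_{\rho\otimes V^*}$, $\R_{\rho\otimes V}$, $\R_\rho$. Over $\C(x,y,z)$ it becomes $\rho^*$ tensored with the Koszul complex of $x,y,z$. The latter is exact in codimension one on $\C^3$, so its determinant in the standard bases is constant. Changing bases gives the formula.
\end{proof}

\subsection*{Central subgroups}
Suppose that $N$ is central. Let $p\in X$ have stabiliser $H_p$, with preimage $G_p\subset G$. Over an analytic neighbourhood of $p$, the space $Y$ is identified with $H_p\Hilb(T_pX)$. If the centre of $S$ on $X$ passes through $p$, a branch of $S$ is a divisor in this local model. Let $v$ be its valuation, $d$ its determinant function, and $\Lambda$ the stalk of the universal cluster at its generic point.

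For a semi-invariant coordinate $u$ at $p$, let $Q=Q(u)$ be the representation of $H_p$ in which $\sigma$ has multiplicity
\begin{equation}\label{Q}
\operatorname{length}\Hom_{H_p}(\sigma,\Lambda/u\Lambda)=d(\sigma\otimes u^{-1})+v(u)\dim\sigma-d(\sigma).
\end{equation}
Summing over $\sigma$ gives $\dim Q=|H_p|\,v(u)$.

\begin{lemma}\label{local}
Suppose that, near $p$, the summand of $\K_X$ with the same $N$-character as $\rho$ is equivariantly quasi-isomorphic to a complex with terms $\phi_i\otimes\OO_X/(u)$, where the $\phi_i$ are representations of $G_p$. Then
\[
n(\rho,S)=\sum_i(-1)^i\langle\rho,\phi_i\otimes Q\rangle_{G_p}.
\]
\end{lemma}
\begin{proof}
The stalk of $\K$ is $\Ind_{G_p}^G(\Lambda\otimes\K_X)$, and $u$ is not a zero divisor on $\Lambda$. Apply Frobenius reciprocity.
\end{proof}

\subsection*{Abelian groups}
Let $A$ be diagonal. The compact surfaces of $A\Hilb(\C^3)$ correspond to the interior lattice points $v=(v_x,v_y,v_z)$ of the junior simplex. Here $d_v(\chi)$ is the least value of $v$ on a monomial of character $\chi$. Call the monomials attaining it \emph{$v$-minimal}.

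The monomial $xyz$ is invariant and has value $1$. So for any divisor $\mu$ of $xyz$, the integer $d_v(\chi/\mu)+v(\mu)-d_v(\chi)$ is $0$ if $\mu$ divides a $v$-minimal monomial of character $\chi$, and is $1$ otherwise. This computes (\ref{Q}) when $H_p$ is Abelian. With Lemma~\ref{dform} it also gives
\begin{equation}\label{graph}
n(\chi,v)=1-\#\{\text{vertices}\}+\#\{\text{edges}\}.
\end{equation}
The graph in question has as vertices those of $x,y,z$, and as edges those of $xy,yz,zx$, that divide a $v$-minimal monomial of character $\chi$. This is the usual formula for semigroup rings; compare~\cite[Chapter~9]{MS}.

\begin{proposition}[Craw]\label{marks}
For each interior point $v$ there are one or two nontrivial characters $\chi$ with $n(\chi,v)>0$, called the \emph{marks} of $v$. Each satisfies $n(\chi,v')=\delta_{vv'}$ for all interior $v'$.
\end{proposition}
\begin{proof}
By~\cite[Proposition~7.3]{Craw} and Proposition~\ref{kappa}, the virtual bundles of~\cite[\S7]{Craw} are our $\V_S$. The nontrivial characters with negative coefficient in them are those marking the vertex. By~\cite[Corollary~4.6]{Craw}, these mark no other vertex and no line, so they occur in no other relation.
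\end{proof}

\section{Monomial groups}\label{s4}

Let $G$ consist of monomial matrices and let $N=A$ be its diagonal subgroup, so that $H\subset S_3$. Elements lying over a $3$-cycle have eigenvalue $1$. Hence $Y$ has two kinds of compact surface.

Those of the first kind correspond to $H$-orbits of interior points $v$. Since $H$ preserves the volume form of $X$, it acts freely in codimension one. Therefore
\begin{equation}\label{first}
n(\rho,v)=\sum_\chi\langle\rho,\chi\rangle_A\,n(\chi,v).
\end{equation}

Those of the second kind correspond to junior elements $g$ lying over a transposition, which we take to exchange $x$ and $y$. Put $G_1=\langle A,g\rangle$. The weights of $g$ are $\alpha$ and $\alpha+\frac12$ on $\langle x,y\rangle$, and $\frac12-2\alpha$ on $z$. So $g^2$ is the interior point $v=(2\alpha,2\alpha,1-4\alpha)$, and $2v_g=v$ on monomials. We call interior points with $v_x=v_y$ \emph{median}, and say that $g$ \emph{lies over} $v$.

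\begin{lemma}\label{invol}
Let $g$ lie over $v$. Then $n(\rho,g)$ is an additive function of $\rho|_{G_1}$, with the following values.
\begin{enumerate}
\item[(i)] On $\Ind_A^{G_1}\chi$ its value is $n(\chi,v)$.
\item[(ii)] Let $\chi$ be $g$-invariant, with $|n(\chi,v)|\le1$. On the two extensions of $\chi$ to $G_1$ its values are $0$ and $n(\chi,v)$, in some order. If $ga$ also lies over $v$, with $a\in A$, the order for $ga$ is the same if $\chi(a)=1$ and is reversed otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
A point stabiliser in $H$ containing a transposition is $\Z/2$ or $S_3$. All its elements have eigenvalue $1$ on the tangent space, so no crepant divisor is centred at the point. Hence the centre of $v_g$ on $X$ is a curve fixed by $g$, with generic stabiliser $\Z/2$. So we may replace $G$ by $G_1$.

Generically the universal $H$-cluster is the blow-up of this curve. Thus the $\chi$-part of the stalk of $\R$ consists of the rational functions of character $\chi$ with $v_g\ge\frac12d_v(\chi)$. It has the basis $m$, $xyz\,m$, where $m$ is a $v$-minimal monomial. Note that $g$ negates $xyz$. It follows that
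\[
d_g(\Ind\chi)=d_v(\chi)+\tfrac12,\qquad d_g(\rho)=\tfrac12\big(d_v(\chi)+\eta(\rho)\big)\quad\text{if $\rho$ extends $\chi$},
\]
where $\eta(\rho)\in\{0,1\}$ is determined by $\rho(g)=e^{2\pi i\,d_g(\rho)}$. Lemma~\ref{dform} now gives (i), and also
\[
2n(\rho,g)=n(\chi,v)+\eta(\rho/z)-\eta(\rho z).
\]
Passing to the other extension of $\chi$ switches both values of $\eta$. Since $z(a)=1$, passing to $ga$ switches both if $\chi(a)\ne1$, and neither otherwise. This proves (ii).
\end{proof}

\begin{lemma}\label{power}
For a median point $v$, let $k=k(v)$ be the largest integer such that $z^k$ is $v$-minimal. Then the character $z^k$ is nontrivial, $n(z^k,v)=\pm1$, and $n(z^k,v')=0$ for every median $v'$ with $v'_z<v_z$.
\end{lemma}
\begin{proof}
As $z^{k+1}$ is not minimal, $xy$ is an edge of the graph in (\ref{graph}). In particular the character is nontrivial and $k\ge1$. The graph has three vertices and, by symmetry, one or three edges. At $v'$ the only minimal monomial is $z^k$.
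\end{proof}

\begin{proposition}\label{monomial}
$Y_A$ has a marking set.
\end{proposition}
\begin{proof}
Suppose that $v$ has trivial stabiliser in $H$, and let $\chi$ be a mark of $v$. Then $\Ind_A^G\chi$ is irreducible. By Proposition~\ref{marks}, (\ref{first}) and Lemma~\ref{invol}(i), its column is the unit vector of the row $v$. We choose one such column for each free orbit and discard these rows. It remains to treat the other rows.

\medskip\noindent\textsc{Case 1:} $H=\Z/3$. Only the centre of the simplex can remain. It has at most two marks, so they are $H$-invariant. An extension of one of them to $G$ has entry $1$.

\medskip\noindent\textsc{Case 2:} $H=\Z/2$. For each median $v$, form a block from the row $v$ and the rows $g$ lying over it. Let $l$ be the order of the character $x/y$ of $A$, and let $A_0\subset A$ be the kernel of $z$. Two elements over $v$ differ by an element of $A_0$. Conjugation by $A$ multiplies $g$ by all elements of a subgroup of order $l$ of the cyclic group $A_0$, and this subgroup contains all squares. So at most two classes lie over $v$.

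If there is none, choose one extension of $z^{k(v)}$. If there is one, choose both extensions. Up to sign their columns in the block are $(1,0)$ and $(1,1)$.

Suppose that there are two, $g$ and $ga$. Then $|A_0|=2l$ and $x^l(a)=-1$. In any invariant Laurent monomial the exponents of $x$ and $y$ agree modulo $2l$. So the invariant Laurent monomials of value zero are generated by $(x/y)^l$ and some $z^q/(xy)^p$ with $p,q>0$.

The monomial $z^qx^l$ is $v$-minimal. Otherwise some monomial of the same character and value would be divisible by $xyz$. It would have the form
\[
x^{l-pi-lj}\,y^{lj-pi}\,z^{q(1+i)},
\]
and positivity of the exponents gives $i\ge0$ and $0<j<1$, which is impossible. Hence $z^qx^l$, $z^qy^l$ and $(xy)^px^l$ are all minimal. By (\ref{graph}), their character is a mark of $v$. It is $g$-invariant and takes the value $-1$ on $a$. Choose one extension of it, and both extensions of $z^{k(v)}$. Up to signs and the order of the last two rows, the columns are $(1,1,0)$, $(1,0,0)$ and $(1,1,1)$.

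Every block thus has determinant $\pm1$. By Lemmas~\ref{invol} and~\ref{power}, the matrix is block triangular when the median points are ordered by $v_z$.

\medskip\noindent\textsc{Case 3:} $H=S_3$. The invariant Laurent monomials modulo $xyz$ form an ideal of the Eisenstein integers that is stable under conjugation. So for some $r$ they are generated by $xyz$ together with
\[
\text{(a)}\quad x^r,\ y^r\qquad\text{or}\qquad\text{(b)}\quad (x/z)^r,\ (y/z)^r .
\]
In both cases $|A_0|=l=r$, so at most one class lies over a median point $v$. There is always one. Indeed, for $g\in G_1\smallsetminus A$ and $b\in A$, replacing $g$ by $gb$ multiplies $x(g^2)$ by $z(b)^{-1}$, and $z(A)=x(A)$. So $v$ has a square root in $G_1\smallsetminus A$, and any such root is junior.

Let $v$ be a median point other than the centre, and put $k=k(v)$. Choose the two representations induced from the extensions of $z^k$ to $G_1$. The values of $k$ below are not divisible by $r$, so both are irreducible. On $G_1$ they restrict to the extension plus $\Ind_A^{G_1}x^k$. To locate their nonzero entries we must therefore find the points $v'$ on the three medians of the simplex with $n(z^k,v')\ne0$. We use (\ref{graph}).
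\begin{itemize}
\item In (a), $k=r(1-v_z)$, and the only possible minimal monomials are $z^k$ and $(xy)^{r-k}$. So $v'_z=v_z$. Either $v'=v$, or $v'$ is twice as far from the centre as $v$.
\item In (b) with $v_z<\frac13$, we have $k=3r(1-v_z)$. The candidates are $(xy)^{3r-k}$ and the products of $z^{k-2r}$ with quadratic monomials in $x^r,y^r,z^r$. So $v'_z=v_z<\min(v'_x,v'_y)$, which forces $v'=v$.
\item In (b) with $v_z>\frac13$, we have $k=r(1-v_z+v_x)$. The candidates are $z^k$, $(xy)^{r-k}x^r$ and $(xy)^{r-k}y^r$. So $v'_z-\min(v'_x,v'_y)=v_z-v_x$. Either $v'=v$, or the unrepeated coordinate of $v'$ is less than $\frac13$.
\end{itemize}
The matrix is again block triangular, and each diagonal block has columns $(1,0)$ and $(1,1)$ up to sign. These columns vanish on the two rows belonging to the centre, if it is a lattice point. We treat those rows last.

In (b) the centre has the $S_3$-invariant mark $z^{2r}$. Since $H^2(S_3,\C^*)=0$, it has two extensions to $G$, with columns $(1,0)$ and $(1,1)$. In (a) the centre occurs when $r=3j$, with marks $x^{2j}y^j$ and $x^jy^{2j}$. A two-dimensional irreducible representation containing these has column $(2,1)$. One of the representations induced from an extension of $z^{2j}$ has column $-(3,1)$. In each case the determinant is $\pm1$.
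\end{proof}

\section{Polyhedral subgroups of $\GL(2,\C)$}\label{s5}

Suppose that $V=W\oplus\C z$, and that the image $H$ of $G$ in $\operatorname{PGL}(W)$ is $A_4$, $S_4$ or $A_5$. Let $N$ be the kernel. It contains $-1\in\GL(W)$, so it is the central subgroup $\frac1{2m}(1,1,-2)$ for some $m$. Then $\epsilon=z^m$ is a character of $H$.

Let $\Gamma\subset\SL(W)$ be the binary group of $H$. Each $\sigma\in\Irr\Gamma$ extends to $\C^*\Gamma\supset G$, with the scalars acting with weight $|\sigma|\in\{0,1\}$. For $0<a<m$ the representations $z^a\sigma$ of $G$ are irreducible, distinct and nontrivial. We say that they have \emph{level} $a$.

\begin{proposition}\label{polyhedral}
$Y_N$ has a marking set.
\end{proposition}
\begin{proof}
\textsc{Step 1:} \emph{the charts.} The variety $X$ is fibred over $\PP^1$ and contains a chain of divisors $S_a$, with weights $\frac1{2m}(a,a,2m-2a)$ for $0\le a\le m$. The divisor $S_a$ is compact when $0<a<m$. Given a basis $x,y$ of $W$ and $0\le a<m$, put $h=m-a$. There is a chart $U_a$ with coordinates
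\[
w=x/y,\qquad u=z^{a+1}/y^{2h-2},\qquad u'=y^{2h}/z^a,
\]
in which $S_a=\{u=0\}$ and $S_{a+1}=\{u'=0\}$. The universal cluster is cut out by $x-wy$ and the maximal minors of
\[
\begin{pmatrix}z&u'&y^{2h-2}\\ u&y^2&z^a\end{pmatrix}.
\]
We compute $\K_X$ by setting $x=y=z=0$ in the resulting Koszul and Hilbert--Burch resolution. For $0<a<m$, the summand of $N$-character $z^a$ is supported on $S_a$. It is $z^a\otimes\OO/(u')$ on $U_{a-1}$ and $z^au'\otimes\OO/(u)$ on $U_a$, placed in degree one. The summand of character $xz^a$ is obtained by twisting by $x$ and shifting once.

The group $H$ has three special orbits on $\PP^1$, with cyclic stabilisers of orders $\nu=2$, $3$ and one of $3,4,5$. Choose a point in each, and take eigencoordinates with $x=0$ there. Then $w$ generates the characters of the stabiliser. Put $\bar\sigma=\sigma\otimes x^{-|\sigma|}$. By Lemma~\ref{local},
\begin{equation}\label{poly}
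-(-1)^{|\sigma|}\,n(z^a\sigma,S)=
\begin{cases}\langle\bar\sigma,Q(u')\rangle&\text{on }U_{a-1},\\
\langle\bar\sigma,u'Q(u)\rangle&\text{on }U_a.\end{cases}
\end{equation}

\medskip\noindent\textsc{Step 2:} \emph{the blocks.} For $0<a<m$, let block $a$ consist of the compact surfaces whose centre lies in $S_a$ but not in $S_{a+1}$. Any compact surface with centre in $S_m$ is added to block $m-1$; we deal with these in Step~4. Columns of level $a$ vanish outside blocks $a$ and $a+1$. So it suffices to find, for each $a$, a unimodular minor of block $a$ using columns of level $a$.

Block $a$ contains the image of $S_a$, with entries $\dim\sigma$ up to the signs in (\ref{poly}). Its other rows come from the special fibres. Suppose that $(w,u',u)$ have weights $(1,b,c)$ modulo $\nu$ on $U_{a-1}$. There is then one row for each junior element of $\frac1\nu(1,b,c)$ with positive second weight. Write $Q(u')=\sum_{j\in J}w^{-j}$. The rule preceding (\ref{graph}) gives no sets $J$ if $b=0$, and the sets $\{0,-1,\dots,-i\}$ for $0\le i\le\nu-2$ if $b=\nu-1$. The other cases are:
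\[
\begin{array}{c|cccccc}
(\nu,b)&(3,1)&(4,1)&(4,2)&(5,1)&(5,2)&(5,3)\\\hline
J&\{0\}&\{0\}&\{0,3\}&\{0\}&\{0\}&\{0\}\\
&&\{0,2\}&&\{0,2\}&\{0,4\}&\{0,3,4\}
\end{array}
\]
In every case the sets are nested, so they determine a partition of $\Z/\nu$.

Represent $w^{-j}$ at the three special points by symbols $e_j$, $f_j$, $g_j$. Set $e_0=f_0=g_0=0$ and $e=e_1$, and identify symbols whose indices lie in the same part. Let $L$ be the resulting lattice, and let $[\sigma]\in L$ be the sum of the three classes $\bar\sigma$. After integral row operations, the column of $z^a\sigma$ is $\pm(\dim\sigma,[\sigma])\in\Z\oplus L$.

\medskip\noindent\textsc{Step 3:} \emph{the minors.} First suppose that all three partitions are discrete. The bundles $\sigma\otimes\OO(-|\sigma|)$ generate $K^H(\PP^1)$, by the resolution of the diagonal. The simple sheaves at the special orbits have fibre classes $w^{-j}(1-w)$. So the columns generate $\Z\oplus L$, which has rank $|\Irr\Gamma|-1$. The two halves of the regular representation of $\Gamma$ give the relation
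\[
\sum_\sigma(-1)^{|\sigma|}\dim\sigma\cdot(\dim\sigma,[\sigma])=0 .
\]
Hence the columns with $\sigma\ne1$ form a basis.

In every other case we choose $\sigma=1$, with column $(1,0)$, and look for a basis of $L$ among the $[\sigma]$. Write $\bb k=\operatorname{Sym}^{k-1}W$, and use primes for other representations of dimension $k$. The character tables give the following classes.
\begin{align*}
A_4:\quad&\bb1'=f_1+g_2,\quad \bb1''=f_2+g_1,\quad \bb2=e+f_1+g_1,\\
&\bb2'=e+f_1+f_2+g_2.\\
S_4:\quad&\bb1'=e+g_2,\quad\bb2=e+f_1+g_1,\quad\bb2'=e+f_1+g_2+g_3,\\
&\bb2''=e+f_1+f_2+g_2,\quad\bb3=2e+f_1+f_2+g_1+g_3,\\
&\bb4=\bb3+f_2+g_2.\\
A_5:\quad&\bb2=e+f_1+g_1,\quad\bb3=2e+f_1+f_2+g_1+g_4,\quad\bb4=\bb3+f_2+g_2,\\
&\bb5=\bb4+f_1+g_3,\quad\bb6=\bb5+e+g_3,\quad\bb2'=e+f_1+g_2+g_4,\\
&\bb3'=2e+f_1+f_2+g_2+g_3,\quad\bb4'=\bb3'+g_1+g_4.
\end{align*}
For each possible set of relations among the $g_j$, the next table lists pivots that eliminate the $g_j$ over $\Z$. It then gives the values of some further classes modulo the pivots.
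\[
{\small
\begin{array}{c|c|c|l}
H&\text{relations}&\text{pivots}&\text{further classes}\\\hline
A_4&\text{all }g_j=0&&\bb1'=f_1,\ \bb1''=f_2,\ \bb2=e+f_1\\
&g_1=g_2&\bb1'&\bb1''=f_2-f_1,\ \bb2=e,\ \bb2'=e+f_2\\
&\text{none}&\bb1',\bb1''&\bb2=e+f_1-f_2,\ \bb2'=e+f_2\\\hline
S_4&\text{all }g_j=0&&\bb1'=e,\ \bb2=e+f_1,\ \bb2''=e+f_1+f_2\\
&g_1=g_2,\ g_3=0&\bb1'&\bb2=f_1,\ \bb2''=f_1+f_2,\ \bb3=e+f_1+f_2\\
&g_1=g_3&\bb1',\bb2&\bb2'=-e,\ \bb3=f_2-f_1,\ \bb4=2f_2-f_1-e\\
&\text{none}&\bb1',\bb2,\bb2'&\bb3=e-f_1+f_2,\ \bb4=2f_2-f_1\\\hline
A_5&\text{all }g_j=0&&\bb2=e+f_1,\ \bb3=2e+f_1+f_2,\ \bb4=\bb3+f_2\\
&g_1=g_2,\ g_3=g_4&\bb2,\bb3&\bb2'=-e-f_2,\ \bb4=f_2-f_1-e,\ \bb6=-2e-f_2\\
&g_1=g_2=g_3&\bb2,\bb3&\bb2'=-e-f_2,\ \bb4=f_2-f_1-e,\ \bb3'=f_2-f_1\\
&g_1=g_3=g_4&\bb2,\bb2'&\bb3=f_2-f_1,\ \bb4=2f_2-f_1,\ \bb3'=e+f_2\\
&\text{none}&\bb2,\bb3,\bb4,\bb5&\bb6=e-f_1,\ \bb2'=f_1-2f_2,\ \bb4'=-f_1-f_2
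\end{array}}
\]
There are six possibilities for what remains of $L$. The symbol $e$ is zero or free, and either $f_1=f_2=0$, or $f_1=f_2$, or $f_1,f_2$ are free. By inspection, in each line and for each possibility, a subset of the further classes is a basis. The only exception is when there are no relations at all, and that case was treated above.

\medskip\noindent\textsc{Step 4:} \emph{the end of the chain.} A compact surface with centre in $S_m$ lies over the origin of a special chart $U_{m-1}$, where $u$ has character $\epsilon$. It needs a junior element with three positive weights. There is none if $\epsilon=1$. If $\epsilon\ne1$ there is exactly one:
\begin{itemize}
\item for $H=A_4$, the element $\frac13(1,1,1)$ at the point of order three where $\epsilon=w$, with $Q(u)=1$ and $u'=w$;
\item for $H=S_4$, the element $\frac14(1,2,1)$ at the point of order four, where $\epsilon=w^2$, with $Q(u)=1+w$ and $u'=w$.
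\end{itemize}
Let $m\ge2$. On $U_{m-2}$ the coordinate $u'$ has character $w^{-2}\epsilon^{-1}$. Together with the second line of (\ref{poly}), this determines $L$ for block $m-1$. For $A_4$, use the symbols $f_j$ for the point just named. The relations are then $e=f_1=0$, and $\bb1',\bb1'',\bb2$ is a basis. For $S_4$ the relations are $f_1=f_2$, $g_1=0$, $g_2=g_3$, and $\bb1',\bb2,\bb3$ is a basis.

If $m=1$, this is the only compact surface. The $N$-invariant summand of $\K_X$ is the Koszul complex of $u,u'$. So $n(\epsilon,S)=\langle\epsilon,(1-u')Q(u)\rangle=-1$, and $\{\epsilon\}$ is a marking set.
\end{proof}

\section{The Hessian groups}\label{s6}

The solvable primitive groups have orders $108$, $216$ and $648$. Each has the Heisenberg group $\Delta(27)$ as a normal subgroup, with quotient $B=\Z/4$, $Q_8$ or $\SL(2,\mathbb F_3)$ respectively. Let $N$ be the centre, of order three.

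\begin{proposition}\label{hessian}
$Y_N$ has a marking set.
\end{proposition}
\begin{proof}
Here $X$ is the total space of $\OO_{\PP^2}(-3)$. At $p\in\PP^2$, let $T^*$ be the cotangent space of $\PP^2$, let $\ell$ be the fibre of $\OO(1)$, and let $u$ be the equation of the zero section. Then $V=\ell(1+T^*)$ and $u=\ell^3=\det T$.

The universal cluster is locally the complete intersection of $x-w_1z$, $y-w_2z$ and $z^3-u$. So Lemma~\ref{local} applies with $\phi_0=1$, $\phi_1=\ell T^*$ and $\phi_2=\ell^{-1}$, one for each character of $N$. For $\tau\in\Irr B$, the representations $\tau$, $V^*\tau$ and $V\tau$ are irreducible, and we obtain
\begin{gather*}
n(\tau,S)=\langle\tau,Q\rangle,\qquad n(V^*\tau,S)=\langle\tau,Q(1+T^*)\rangle,\\
-n(V\tau,S)=\langle\tau,QT^*(1+T)\rangle .
\end{gather*}
We omit the last minus sign in the matrices below.

\medskip\noindent\textsc{Case 1:} $|G|=648$. We recall the action of the Hessian group $H$ on $\PP^2$; see~\cite{AD}. The nine harmonic polars are fixed by involutions. The twelve inflection lines, which we call mirrors, are fixed by elements of order three. The other elements of order three fix $u$ at their fixed points, so they give no compact surface. The special points of these lines form four orbits: the nine flexes, the twelve vertices of the inflection triangles, and one orbit each with stabiliser $\Z/4$ and $\Z/6$.

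At a flex, $H_p\cong B$ acts on $U=T^*$ as a reflection group with four mirrors. Put $\eta=\det U$, and let $\Theta\in\Irr B$ have dimension three. At a vertex, $H_p$ is the reflection group $G(3,1,2)$. Write $s$, $w$, $\psi$ for characters of orders $2$, $3$, $4$, where $w$ is the conormal character of a mirror. The compact surfaces are as follows; the last weight is that of $u$.
\[
\begin{array}{c|l|c|c|c}
&\text{centre}&T^*&\text{weights}&Q\\\hline
1&\PP^2&1+1&(0,0,1)&1\\
2&\text{polar}&1+s&\frac12(0,1,1)&1\\
3&\text{mirror}&1+w&\frac13(0,2,1)&1\\
4&\text{mirror}&1+w&\frac13(0,1,2)&1+w\\
5&\Z/4\text{ point}&\psi+\psi^2&\frac14(1,2,1)&1\\
6&\Z/6\text{ point}&s+w&\frac16(3,2,1)&1\\
7&\text{flex}&U&\frac16(1,3,2)&1+2U+\Theta\\
8&\text{vertex}&T^*&\frac13(1,1,1)&1+1+T^*+T\\
9&\text{vertex}&T^*&\frac16(1,4,1)&1+T^*
\end{array}
\]
The first six values of $Q$ come from the Abelian rule in \S\ref{s3}.

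In row 7, $\dim Q=8$, and $Q$ contains $1$ and $\Theta$ by (\ref{Q}). The determinant of the linear and cubic covariants of type $U$ is the product of the four mirrors, so $d(U)\le\frac23$. The two components of a covariant of type $U\otimes u^{-1}$ have values congruent to $\frac56$ and $\frac16$ modulo $\Z$. The value $\frac16$ cannot occur, because such a covariant has no linear term. So $d(U\otimes u^{-1})\ge2$, and (\ref{Q}) shows that $U$ occurs twice.

In rows 8 and 9, let $x_1,x_2$ be the standard coordinates for $G(3,1,2)$. In row 9, $\dim Q=3$ and $u^6$ is a uniformiser. So $\Lambda/u\Lambda$ is generated over the residue field by $x_1,x_2$, which gives $Q=1+T^*$. In row 8, $\dim Q=6$ and $x_1^3+x_2^3$ is a uniformiser. The functions $x_1x_2/u^2$ and $(x_1^3-x_2^3)/u^3$ are invariant units. Hence $Q$ is the class of $\C[x_1,x_2]/(x_1x_2,\,x_1^3-x_2^3)$, as listed.

To compute the entries we use the following rules.
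\begin{itemize}
\item On $\Z/6$ and its subgroups, $\eta=w$, $U^*=s(1+w^2)$ and $\Theta=1+w+w^2$.
\item On $\Z/4$, $\eta=1$, $U^*=\psi+\psi^3$ and $\Theta=1+2\psi^2$.
\item At a flex, $U^*=U\eta^2$, $U^2=\eta+\Theta$, $U\Theta=U(1+\eta+\eta^2)$ and $\Theta^2=1+\eta+\eta^2+2\Theta$.
\item At a vertex, $\tau$ factors through the quotient $\Z/6$ of $H_p$. The parts of $T^*$, $T^*T^*$, $T^*T$ and $T^*T^*T$ that factor through it are $0$, $w(1+s)$, $1+s$ and $w^2(1+s)$.
\end{itemize}
The result is:
\[
\begin{array}{c|cccc|ccc|cc}
&\eta^2&\eta&U^*&\Theta&V^*&V^*U^*&V^*\Theta&V\eta&VU^*\\\hline
r_1&1&1&2&3&3&6&9&6&12\\
r_2&1&1&0&3&2&2&6&3&6\\
r_3&0&0&1&1&2&2&3&2&4\\
r_4&0&1&1&2&2&3&6&5&7\\
r_5&1&1&0&1&1&1&3&2&3\\
r_6&0&0&0&1&1&1&2&1&2\\
r_7&0&0&0&1&1&1&3&3&3\\
r_8&0&0&0&2&3&1&4&2&4\\
r_9&0&0&0&1&1&0&2&1&2
\end{array}
\]
Let $\varepsilon_1,\dots,\varepsilon_9$ be the standard row vectors. Then $r_6-r_9=\varepsilon_6$ and $r_8-2r_9=\varepsilon_5+\varepsilon_6$. Modulo these,
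\begin{gather*}
r_1-r_5-2r_3=\varepsilon_9,\qquad r_5+2r_6-r_2=\varepsilon_7+\varepsilon_8+\varepsilon_9,\\
r_7-r_6=\varepsilon_7+2\varepsilon_8+\varepsilon_9 .
\end{gather*}
Finally, $r_6,r_3,r_4,r_5$ are unitriangular in the first four columns. So the determinant is $\pm1$.

\medskip\noindent\textsc{Case 2:} $|G|=108$ or $216$. Only surfaces of types $1$, $2$ and $5$ occur. There is one each of types $1$ and $2$. For $B=\Z/4$ there are two of type $5$, with $T^*=\psi^{\pm1}+\psi^2$. For $B=Q_8$ there are three, one for the kernel of each nontrivial character $\psi_1,\psi_2,\psi_3$. Take the columns $\psi,\psi^2,V^*\psi,V^*\psi^3$ in the first case, and $\psi_1,\psi_2,\psi_3,V^*U,V\psi_1$ in the second. The matrices are
\[
\begin{pmatrix}1&1&3&3\\0&1&1&1\\0&0&1&0\\0&0&0&1\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}1&1&1&6&6\\1&1&1&2&3\\1&0&0&1&2\\0&1&0&1&1\\0&0&1&1&1\end{pmatrix},
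\]
and both have determinant $\pm1$.
\end{proof}

\section{Relations on $G\Hilb$ from linkage}\label{s7}

In this section $Y=G\Hilb(\C^3)$. Let $\Omega\subset\GL(3,\C)$ be a nontrivial finite group generated by reflections of order two. Let $\delta$ be the product of the equations of its mirrors, and put $G_0=\Omega\cap\SL(3,\C)$. Assume that $G$ contains $G_0$, normalises $\Omega$ and fixes $\delta$, and that $G/G_0$ is Abelian with character group $\Xi$.

Fix a reflection $s\in\Omega$ and a character $\epsilon\in\Xi$. Then $s$ normalises $G$ and acts trivially on $G/G_0$. So $\rho^\dagger=\epsilon\otimes(\rho^s)^*$ defines an involution of $\Irr G$ that preserves $\Xi$. Let $\Pi\subset\Pic(Y)$ be the subgroup generated by the $\R_\xi$ with $\xi\in\Xi$. Let $Y^\circ\subset Y$ be the open set on which all the multiplication maps $\R_\xi\otimes\R_{\epsilon/\xi}\to\R_\epsilon$ are isomorphisms.

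The next proof shows that over $Y^\circ$ a cluster and its mirror image are linked, in the sense of Peskine and Szpiro~\cite{PS}.

\begin{proposition}\label{link}
Suppose that
\begin{enumerate}
\item[(a)] every prime divisor in $Y\smallsetminus Y^\circ$ has its class in $\Pi$, and
\item[(b)] every coset of $G_0$ in $G$ contains an element with eigenvalue $1$.
\end{enumerate}
Then $\det\R_\rho\equiv\det\R_{\rho^\dagger}$ modulo $\Pi$ for all $\rho$. Choosing one member of each pair $\rho\ne\rho^\dagger$ outside $\Xi$ gives a marking set.
\end{proposition}
\begin{proof}
Put $\mathcal B=\R^{G_0}=\bigoplus_\xi\R_\xi\otimes\xi$ and $\mathcal A=\mathcal B\otimes_{P^\Omega}P$. By Chevalley's theorem, $P$ is equivariantly the tensor product of $P^\Omega$ with the coinvariant algebra. So $\mathcal A$ has rank $2|G|$, and each $\mathcal A_\rho$ is a direct sum of line bundles $\R_\xi$.

The coinvariant algebra is Gorenstein with socle $\delta$. Hence
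\[
(f,f')\longmapsto\delta^{-1}\sum_{t\in\Omega}\det(t)\,t(ff')
\]
is a perfect $G$-equivariant pairing on $P$ over $P^\Omega$. Combining it with the projection $\mathcal B\to\R_\epsilon\otimes\epsilon$ gives a pairing on $\mathcal A$. This pairing factors through multiplication and is perfect over $Y^\circ$.

Consider the two surjections of algebras $\mathcal A\to\R$ given by $b\otimes f\mapsto bf$ and $b\otimes f\mapsto b\,s(f)$. Their kernels $\mathcal I$ and $\mathcal I'$ are $G$-invariant subbundles of rank $|G|$. The maps send $1\otimes\delta$ to the scalars $\delta$ and $-\delta$. So $\mathcal A\cong\R\times\R$ generically, and therefore $\mathcal I\mathcal I'=0$. Over $Y^\circ$ it follows that
\[
\mathcal I\cong(\mathcal A/\mathcal I')^\vee\otimes\R_\epsilon\otimes\epsilon .
\]
Now $\mathcal A/\mathcal I'$ is $\R$ with its action twisted by $s$. Taking isotypic parts gives exact sequences
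\[
0\to\R_{\rho^\dagger}^\vee\otimes\R_\epsilon\to\mathcal A_\rho\to\R_\rho\to0
\]
on $Y^\circ$. With (a), their determinants prove the first claim.

The number of pairs $\rho\ne\rho^\dagger$ is the dimension of the $(-1)$-eigenspace of $\dagger$ on class functions. Inversion exchanges the junior and non-junior elements without eigenvalue $1$, so their classes contribute $b_4(Y)$ to this dimension. By (b), the span of $\Xi$ restricts injectively to the remaining classes. So those classes contribute at least the number of pairs inside $\Xi$.

Hence there are at least $b_4(Y)$ pairs outside $\Xi$. Deleting one member of each leaves at most $|\Irr G|-1-b_4(Y)=b_2(Y)$ nontrivial representations. Their first Chern classes still generate $H^2(Y,\Z)$, so they form a basis. Apply Lemma~\ref{crit}.
\end{proof}

\begin{proposition}\label{ghilb}
$G\Hilb(\C^3)$ has a marking set for every group listed at the end of Theorem~\ref{thmB}.
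\end{proposition}
\begin{proof}
The Abelian case is Proposition~\ref{marks}. For the others we use the notation of Shephard and Todd~\cite{ST}. By~\cite{YY} there are five irreducible groups that are not solvable, of orders $60$, $168$, $1080$, $180$ and $504$.

\medskip\noindent\textsc{Case 1:} $G=G_0$. Conditions (a) and (b) are trivially satisfied. This covers the groups of orders $60$, $168$ and $1080$, with $\Omega=G_{23}$, $G_{24}$ and $G_{27}$. It also covers $\Delta(3r^2)$, with $\Omega=G(r,r,3)$, and $\Delta(6r^2)$ for even $r$, with $\Omega=G(r,r/2,3)$.

\medskip\noindent\textsc{Case 2:} $G=\Delta(6r^2)$ with $r$ odd. Take $\Omega=G(r,r,3)$, so that $G=\langle G_0,-s\rangle$. The element $-s$ has eigenvalue $1$, and it fixes $\delta$ because $\deg\delta=3r$ is odd. With $\epsilon\ne1$ we have $Y^\circ=Y$.

\medskip\noindent\textsc{Case 3:} $G=G_0\times\Z/3$ with $|G_0|=60$ or $168$. Take $\Omega=G_0\times\{\pm1\}$. Then $P^\Omega=\C[f,f_6,f']$, and the degrees of $(f,f_6,f',\delta)$ are $(2,6,10,15)$ or $(4,6,14,21)$. The plane curve $f=0$ is a smooth conic or the Klein quartic. The nontrivial stabilisers of its points in $G_0$ have prime order. Each nontrivial coset of $G_0$ contains exactly one class with eigenvalue $1$, consisting of scalar multiples of the elements of order three. This gives (b).

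Let $\xi$ be the character of $f$, and let $\epsilon=\xi^2$, which is the character of $f'$. The complement of $Y^\circ$ is the zero locus of $\R_\xi^{\otimes2}\to\R_\epsilon$. To prove (a), it suffices to show that the zero divisor of this map is prime or empty.

Its components are exceptional. For $v=v_g$ we have
\[
d(\xi)=\min(v(f),2v(f')),\qquad d(\epsilon)=\min(2v(f),v(f')).
\]
The order of vanishing is the integer $2d(\xi)-d(\epsilon)$. It is at most $2v(f)$, and it is zero if $2v(f)\le v(f')$. Let $\alpha$ be the least weight of $g$, and let $E\subset\C^3$ be the corresponding eigenspace. A form $\varphi$ satisfies $v(\varphi)\ge\alpha\deg\varphi$, with equality exactly when $\varphi|_E\ne0$. So the order is zero if $f|_E\ne0$. Otherwise $E$ is a point of the curve $f=0$, and there are two possibilities.

Suppose that $\alpha>0$. If $E$ lay on a mirror, its stabiliser in $G_0$ would be generated by the corresponding involution. Then $g$ would be scalar on the mirror, contradicting $\dim E=1$. So
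\[
v(\delta)=\alpha\deg\delta\le\tfrac32v(f').
\]
On the other hand $\delta$ is the Jacobian of $f,f_6,f'$, so $v(\delta)\ge v(f)+v(f_6)+v(f')-1$. As $f_6$ is $G$-invariant, $v(f_6)$ is a positive integer. Hence $2v(f)\le v(f')$, and the order is zero.

Suppose that $\alpha=0$. Smoothness of the curve gives $0<v(f)<1$. Since $\xi(g)=e^{2\pi i\,v(f)}$, the value $v(f)$ is $\frac13$ or $\frac23$, and it determines the class of $g$. The order is zero in the first case and at most one in the second. This proves (a).
\end{proof}

\section{The McKay correspondence}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By the classification~\cite{YY}, $G$ is conjugate to one of the following:
\begin{itemize}
\item a monomial group (this includes the Abelian groups and the reducible groups of dihedral type);
\item a reducible group as in \S\ref{s5};
\item one of the three Hessian groups;
\item one of the five irreducible groups that are not solvable.
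\end{itemize}
Propositions~\ref{monomial}, \ref{polyhedral}, \ref{hessian} and~\ref{ghilb} provide $N$ and a marking set $M$ in each case. A nonzero term in the expansion of the determinant gives a bijection $S\mapsto\rho_S$ onto $M$ with $n(\rho_S,S)\ne0$. Part (i) is now Lemma~\ref{crit}, and part (ii) is Proposition~\ref{dual}. The correspondence (\ref{bij}) sends the trivial representation to $1$, each $\rho_S$ to $c_2(\V_S)$, and every other $\rho$ to $c_1(\R_\rho)$.

Let $Y'$ be any projective crepant resolution, written as $\mathcal M_\theta$. It is isomorphic to $Y_N$ in codimension one. This identifies the compact surfaces and the Picard groups, and hence, by Proposition~\ref{kappa}, the groups $H^2$. On $Y'$ we attach to each unmarked nontrivial $\rho$ the class of the strict transform of $\det\R_\rho$. We attach to $\rho_S$ the class $c_2(\V_S)$ formed from the tautological bundles of $Y'$. Together with $1$, these classes form a graded basis.
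\end{proof}

\begin{remark}\label{natural}
On $G\Hilb(\C^3)$, the bijection of Theorem~\ref{thmA} commutes with the normaliser of $G$ in $\GL(3,\C)$. In general no bijection with a graded basis does so. For the diagonal group $(\Z/3)^2$, both $H^0$ and $H^4$ have rank one and are fixed by the permutations of $x,y,z$. However, only the trivial character is fixed by all these permutations. So the choice that Craw~\cite[Remark~7.4]{Craw} makes at a del Pezzo surface of degree six cannot be avoided by any other graded construction.
\end{remark}

\end{document}
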